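\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Sp{\mathbb S^{k-1}}
\def\eps{\varepsilon}
\def\vf{\varphi}
\def\DD{\mathcal D}
\def\MM{\mathcal M}
\def\TT{\mathcal T}
\def\HH{\mathcal H}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Analyticity of the singular strata]{Analyticity of all the singular strata in the nondegenerate obstacle problem for the fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
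We consider the problem $\min\{(-\Delta)^su,u-\vf\}=0$ with a real analytic obstacle and $s\in(0,1]$. We prove that, for every $k$, the $k$-th stratum of quadratic singular points is a real analytic $k$-dimensional manifold outside a relatively closed set of Hausdorff dimension at most $k-1$. Near this manifold the solution is analytic and has no other contact points. The bound $k-1$ is optimal. The same result holds at every even frequency, for the points whose blow-up vanishes only on its spine.

The main step is a unique continuation theorem in arbitrary codimension. It rests on the positivity of the Taylor coefficients of the Riesz kernel, averaged along complex geodesics.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Obstacle problem for the fractional Laplacian}
Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $\vf$ be real analytic in $\Omega$. Given $s\in(0,1]$, let $u$ be a solution, continuous in $\Omega$, of
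\begin{equation}\label{pb}
\min\{(-\Delta)^su,\,u-\vf\}=0\qquad\text{in }\Omega .
\end{equation}
If $s<1$, the function $u$ is defined on $\R^n$ and $\int|u|(1+|x|)^{-n-2s}dx<\infty$. If $s=1$, then \eqref{pb} is the classical obstacle problem, and we assume $n\ge3$ and $\Delta\vf<0$. We write
$$v:=u-\vf,\qquad\Lambda:=\{v=0\},\qquad\Gamma:=\partial\Lambda\cap\Omega$$
for the height above the obstacle, the contact set and the free boundary.

\subsection{The singular set}
Let $\Gamma_{2m}$ be the set of free boundary points with frequency $2m$. For $s=1$, $\Gamma_2$ is the usual singular set and the other $\Gamma_{2m}$ are empty. By \cite{caf,mon,gp,gr}, at every $x_0\in\Gamma_{2m}$ we have
$$v(x_0+x)=p_{x_0}(x)+o(|x|^{2m}),$$
where $p_{x_0}\ge0$ is a nonzero $2m$-homogeneous polynomial. Its \emph{spine} is the subspace $L_{x_0}:=\{\xi:\xi\cdot\nabla p_{x_0}\equiv0\}$. The $k$-th stratum is
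$$\Gamma_{2m}^k:=\{x_0\in\Gamma_{2m}:\dim L_{x_0}=k\},\qquad k=0,\dots,n-1 .$$
We call $x_0$ \emph{elliptic} if $p_{x_0}>0$ outside $L_{x_0}$, and we denote by $\Sigma_{2m}^k$ the set of elliptic points of $\Gamma^k_{2m}$. Ellipticity is automatic if $m=1$ or $k=n-1$:
$$\Sigma_2^k=\Gamma_2^k\ \text{ for all }k,\qquad\Sigma_{2m}^{n-1}=\Gamma_{2m}^{n-1}\ \text{ for all }m.$$

We say that the problem is \emph{nondegenerate} if every free boundary point is regular or belongs to $\Gamma_2$. This is the case for $s=1$ \cite{caf}. By Barrios, Figalli and Ros-Oton \cite{bfr}, it is also the case for $s<1$ if $u$ is the global solution vanishing at infinity, $\vf\in C^{3,\alpha}(\R^n)$, the set $\Omega=\{\vf>0\}$ is bounded, and $\Delta\vf\le-c_0<0$ in $\Omega$.

\subsection{State of the art}
The regular part of the free boundary is an analytic hypersurface \cite{kn,krs}. The known results on the singular set are covering theorems.

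For $s=1$, Caffarelli \cite{caf} covered each stratum by $C^1$ manifolds, and Colombo, Spolaor and Velichkov \cite{csv1} obtained $C^{1,\log}$ manifolds. Figalli and Serra \cite{fs} reached $C^2$ regularity for $\Gamma^k_2$ outside a set of dimension $k-1$. Building on \cite{frs}, Franceschini and Zato\'n \cite{fz} reached $C^\infty$ regularity for the top stratum $k=n-1$, outside a set of dimension $n-2$. In the plane, Sakai \cite{sak} described the singular set completely for analytic data, by complex analysis. Schaeffer's examples \cite{sch} show that no such description holds for $C^\infty$ data.

For $s<1$, the $C^1$ covering is due to Garofalo and Petrosyan \cite{gp} and to Garofalo and Ros-Oton \cite{gr}. Logarithmic epiperimetric inequalities improve it to $C^{1,\log}$, as shown in \cite{csv2} for $s=\frac12$ and by Carducci \cite{car} for every $s$. Fern\'andez-Real and Jhaveri \cite{fj} proved $C^2$ regularity, outside a set of dimension $k-1$, when $m=1$ or $k=n-1$. For $s=\frac12$, Franceschini and Serra \cite{frse} covered the free boundary by $C^\infty$ manifolds up to a set of dimension $n-2$.

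For the strata with $k\le n-2$ these results stop at $C^2$. They also leave open whether a stratum fills the manifolds that cover it, or can be a Cantor-like subset of them.

\subsection{Main results}
We answer both questions for every stratum of the nondegenerate problem, and more generally for every $\Sigma^k_{2m}$. Points of $\Sigma^0_{2m}$ are isolated in $\Lambda$, so we take $k\ge1$.

\begin{theorem}[Analyticity of the strata]\label{thm1}
Let $u$ solve \eqref{pb}, $m\ge1$ and $1\le k\le n-1$. Then $\Sigma^k_{2m}$ is the disjoint union of two sets $\mathcal A$ and $\mathcal S$ with the following properties.
\begin{enumerate}
\item Every point of $\mathcal A$ has a neighborhood $U$ in which $(-\Delta)^su=0$ and $u$ is analytic. The set $\Lambda\cap U=\mathcal A\cap U$ is a real analytic submanifold of dimension $k$.
\item $\mathcal S$ is closed in $\Sigma^k_{2m}$ and $\dim_\HH\mathcal S\le k-1$.
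\item At every $x_0\in\mathcal S$ we have $\liminf_{r\to0}r^{-k}\HH^k_\infty(\Gamma_{2m}\cap B_r(x_0))=0$.
\end{enumerate}
\end{theorem}

Here $\HH^k_\infty$ is the Hausdorff content. Part (3) is a pointwise criterion for analyticity, and it gives the last statement of the next corollary.

\begin{corollary}\label{cor}
Suppose that the problem is nondegenerate and let $1\le k\le n-1$.
\begin{enumerate}
\item Either $\dim_\HH\Gamma_2^k\le k-1$, or $\Gamma^k_2$ contains a $k$-dimensional analytic manifold which is open in $\Lambda$.
\item The points of $\Gamma_2^k$ that are limits of regular points form a set of dimension at most $k-1$.
\item Let $M\subset\Gamma_2$ be a $k$-dimensional $C^1$ submanifold, possibly with boundary. Near every point of $M\cap\Gamma^k_2$, including boundary points of $M$, the contact set is a $k$-dimensional analytic manifold without boundary.
\end{enumerate}
\end{corollary}

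The core of the paper is the following unique continuation theorem. Let $\mu$ be the nonnegative measure $(-\Delta)^su$, normalized as in Section \ref{prel}. If $\mu(B_r(x_0))=O(r^N)$ for all $N$, then $v$ has a formal Taylor series at $x_0$, a priori divergent. We say that $x_0\in\Sigma^k_{2m}$ has \emph{infinite order} if this happens and, in addition, the series vanishes to order $2m$ along a formal $k$-dimensional submanifold. All other points of $\Sigma^k_{2m}$ have \emph{finite order}.

\begin{theorem}[Unique continuation]\label{thm2}
If $x_0\in\Sigma^k_{2m}$ has infinite order, then $\mu=0$ in a neighborhood of $x_0$.
\end{theorem}

Remark \ref{sharp} shows that the bound $k-1$ is optimal, and that neither analyticity nor ellipticity can be dropped from Theorem \ref{thm1}. We prove nothing at non-elliptic points, which exist only when $s<1$, $m\ge2$ and $k\le n-2$.

We describe the idea of Theorem \ref{thm2}. Up to an analytic function, $v$ is the Riesz potential of $\mu$, and $\mu$ is concentrated near the formal submanifold. Average $v$ over the geodesic spheres of this submanifold. The Taylor coefficients of the average vanish. On the other hand, a mass at distance $r$ contributes a \emph{positive} amount of size roughly $r^{-j}$ to the $j$-th coefficient, for large even $j$. As in Pringsheim's theorem, these contributions cannot cancel, so there is no mass near $x_0$.

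The difficulty is that the submanifold is only formal. We replace it by a sequence of analytic approximations, in an iteration of Nash--Moser type. The iteration converges because we work on complex domains on which the positivity holds with no loss of radius.

The coefficient asymptotics follow the classical method of Darboux (see \cite{fl}). The reduction to points of infinite order uses the second blow-up of \cite{fs,fj} and curved approximate solutions in the spirit of \cite{frs,fz}. A count of doubling scales takes the place of their monotonicity formulas.

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{prel} fixes the notation and collects the known results that we use.
\item Section \ref{finite} estimates the size of the set of points of finite order.
\item Section \ref{kernel} studies the Riesz kernel along complex geodesics.
\item Section \ref{uc} contains the proof of Theorem \ref{thm2}.
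\item Section \ref{final} contains the proofs of Theorem \ref{thm1} and Corollary \ref{cor}.
\end{itemize}

\section{Preliminaries}\label{prel}
Throughout the paper
$$d:=2m,\qquad\gamma:=\tfrac{n-2s}2>0 .$$

\subsection{The Riesz kernel}
For $x\in\C^n$ we write $x^2=x\cdot x$ for the bilinear square and $|x|$ for the Hermitian norm. We set $K(x):=(x^2)^{-\gamma}$, using the principal branch on $\C\setminus\R_-$, where $\R_-=(-\infty,0]$.

Suppose that $0\in\Gamma$. We restrict $(-\Delta)^su$ to a small ball centered at $0$ and multiply it by a positive constant. This gives a finite measure $\mu\ge0$ such that, in that ball,
\begin{equation}\label{rep}
v=v^{\rm an}+K*\mu,\qquad v=0\text{ on }\supp\mu,
\end{equation}
with $v^{\rm an}$ analytic. Indeed, $u-K*\mu$ is $s$-harmonic there, hence analytic. The rescalings
$$v_r(x):=r^{-d}v(rx),\qquad\mu_r(E):=r^{-d-2\gamma}\mu(rE)$$
satisfy \eqref{rep} with $v_r^{\rm an}(x):=r^{-d}v^{\rm an}(rx)$.

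For $y\in\R^n\setminus\{0\}$, let $T^N_y$ be the Taylor polynomial of degree $N$ of $K(\cdot-y)$ at $0$, and let $K_y^N:=K(\cdot-y)-T_y^N$. For $x\in\C^n$,
\begin{equation}\label{tay}
|T_y^N(x)|\le C\sum_{l\le N}\frac{|x|^l}{|y|^{2\gamma+l}},\qquad
|K_y^N(x)|\le C\frac{|x|^{N+1}}{|y|^{2\gamma+N+1}}\quad\text{if }|y|\ge2|x| .
\end{equation}
Since $K>0$ on $\R^n$, it follows that
\begin{equation}\label{low}
K_y^N(x)\ge-C|x|^{N+1}|y|^{-2\gamma-N-1}\qquad\text{for all real }x,y.
\end{equation}

\subsection{Uniform expansion at singular points}
\begin{lemma}\label{unif}
Let $0\in\Gamma_d$ and $p=p_0$. For every $\eta>0$ there is $\rho_0>0$ such that, for all $y\in\Gamma_d\cap B_{\rho_0}$ and $\rho\le\rho_0$,
$$\sup_{B_\rho}|v(y+\cdot)-p|\le\eta\rho^d,\qquad\mu(B_\rho(y))\le\eta\rho^{d+2\gamma}.$$
\end{lemma}
\begin{proof}
Let $s<1$, $a=1-2s$ and $L_a=\operatorname{div}(|x_{n+1}|^a\nabla\cdot)$. Subtract the even $L_a$-harmonic extension of $\vf$ from the Caffarelli--Silvestre extension of $u$. The result $\tilde v$ solves the thin obstacle problem with zero obstacle. Let $\tilde p$ be the even $L_a$-harmonic extension of $p$. By the Monneau formula of \cite{gr}, for $y\in\Gamma_d$ the quantity
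$$\rho^{-n-a-2d}\int_{\partial B_\rho(y)}(\tilde v-\tilde p(\cdot-y))^2|x_{n+1}|^a$$
is nondecreasing in $\rho$. It tends to $0$ as $\rho\to0$ when $y=0$, and it is continuous in $y$. So it is uniformly small for small $|y|$ and $\rho$.

The function $|\tilde v-\tilde p(\cdot-y)|$ is $L_a$-subharmonic, which gives the first bound. The second follows by testing $L_a(\tilde v-\tilde p(\cdot-y))=-c\mu$ with a cutoff.

For $s=1$, the first bound is the uniform expansion of \cite{caf,mon}, together with the continuity of $y\mapsto p_y$. The second follows by testing $\Delta(v-p(\cdot-y))=\Delta\vf(0)-\Delta\vf-c\mu$.
\end{proof}

\subsection{Points of infinite order}\label{formal}
Let $0\in\Sigma^k_d$ and $p=p_0$. We use coordinates $x=(x',x'')\in\R^k\times\R^{n-k}$ in which the spine is $L=\{x''=0\}$. Then $p=p(x'')\ge c|x''|^d$. We identify $\xi\in\C^{n-k}$ with $(0,\xi)$, and $\theta\in\R^k$ with $(\theta,0)$.

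Since $p$ has no invariant direction in $\R^{n-k}$, its derivatives of order $d-1$ span the linear forms in $x''$. So there is a vector $\DD$ of real constant coefficient operators in $x''$, homogeneous of order $d-1$, such that
$$\DD p=x''.$$
If $P$ is a function close to $p$, or a formal series starting with $p$, the equation $\DD P=0$ defines a graph $x''=\phi(x')$. We set
\begin{equation}\label{omega}
\omega_\alpha(x'):=(\partial^\alpha_{x''}P)(x',\phi(x')),\qquad|\alpha|<d .
\end{equation}

We say that $\mu$ is \emph{flat} if $\mu(B_r)=O(r^N)$ for all $N$. In that case we can expand \eqref{rep} under the integral sign. By \eqref{tay}, this gives the unique formal series $P$ such that $\fint_{B_r}|v-P_{\le N}|=O(r^{N+1})$ for all $N$. It starts with $p$. The origin has infinite order exactly when $\mu$ is flat and all the formal series $\omega_\alpha$ are zero.

\subsection{A thin obstacle problem on the spine}\label{thin}
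If $2\gamma\ge k$, no nonzero measure on $L$ has finite $K$-energy \cite{lan}. The opposite case $2\gamma<k$ occurs only when $k=n-1$ and $s>\frac12$. We call it the \emph{case of positive capacity}.

In this case we put $a'=2-2s\in[0,1)$. Then $K$ is a fundamental solution of $L_{a'}=\operatorname{div}(|x_n|^{a'}\nabla\cdot)$ in $\R^n$. By a \emph{thin solution} we mean a continuous $W\in H^1_{\rm loc}(\R^n,|x_n|^{a'})$, even in $x_n$ and nonnegative on $L$, such that $-L_{a'}W$ is a nonnegative measure supported in $L\cap\{W=0\}$. This is the extension of the obstacle problem of order $s-\frac12$ on $L$.

We use the following facts about a thin solution $W\not\equiv0$.
\begin{enumerate}
\item[(F1)] For $x\in L$, Almgren's frequency $N^x(r,W)$ is nondecreasing in $r$. It is constant only if $W$ is homogeneous about $x$. Normalized solutions with bounded frequency form a compact family, and $N^x(0^+,W)$ is upper semicontinuous in $(x,W)$. See \cite{css,fosp}.
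\item[(F2)] If $\fint_{B_R}|W|\le CR^\lambda$ for large $R$, then $N^x(r,W)\le\lambda$ for all $x\in L$ and $r>0$. If $\fint_{B_\rho(x)}|W|\le C\rho^\lambda$ for small $\rho$, then $N^x(0^+,W)\ge\lambda$. This follows from (F1), since $|W|$ is $L_{a'}$-subharmonic.
\item[(F3)] There is $c>0$ such that no homogeneous thin solution has degree in $(d-c,d)$. This is the frequency gap of \cite[Proposition 1.3]{car}; see also \cite{csv2}.
\end{enumerate}
We fix $\beta\in(d-1,d)$. In the case of positive capacity we choose it inside the gap of (F3), and we set
$$\mathcal N(W):=\{x\in L:N^x(0^+,W)\ge\min\{\beta,2\}\}.$$

Let $\mathcal Z_N$ be the family of the zero sets of nonzero polynomials on $L$ of degree at most $N$. In the case of positive capacity we add to it the sets $\mathcal N(W)$, where $W$ has frequency at most $N$ at all centers and radii.

\begin{lemma}\label{cover}
For $\kappa>0$ there is $C_*=C_*(n,s,d,N,\kappa)$ with the following property. For $Z\in\mathcal Z_N$ and $\eta\in(0,1)$, the set $Z\cap\overline B_1$ is covered by $C_*\eta^{-(k-1+\kappa)}$ open balls of radius $\eta$.
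\end{lemma}
\begin{proof}
Every $Z\in\mathcal Z_N$ has dimension at most $k-1$. For $\mathcal N(W)$ this is Federer's dimension reduction \cite{sim}, because a homogeneous thin solution that depends only on $x_n$ has degree $0$ or $2s-1$, and $2s-1\le1<\beta$.

The family $\mathcal Z_N$ is invariant under dilations and translations of $L$. Moreover, every sequence in $\mathcal Z_N$ has a subsequence whose limit points lie in a member of $\mathcal Z_N$. Hence there is $\rho_0>0$ such that each $Z\cap\overline B_1$ is covered by balls with radii $r_i\in[\rho_0,\frac12]$ and $\sum r_i^{k-1+\kappa}\le1$. We repeat this covering inside every ball of radius larger than $\eta$. In the end all radii lie in $[\rho_0\eta,\eta]$, and still $\sum r_i^{k-1+\kappa}\le1$.
\end{proof}

\section{Points of finite order}\label{finite}
In this section we prove the following result.

\begin{proposition}\label{fin}
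The points of finite order of $\Sigma^k_d$ form a set of Hausdorff dimension at most $k-1$. At each of them, $\liminf_{r\to0}r^{-k}\HH^k_\infty(\Gamma_d\cap B_r(x_0))=0$.
\end{proposition}

\subsection{The linearized problem}
\begin{lemma}\label{lin}
Let $\mu_i\ge0$ converge weakly to a measure $\mu_\infty$ supported in $L$. Let $S_i$ be the graphs of continuous functions $\phi_i$ that tend to $0$ locally uniformly on $L$. Let $w_i,w$ be functions such that, for every $R$ and every cutoff $\chi$ equal to $1$ on $B_{2R}$,
$$w_i-K*(\chi\mu_i)\to w-K*(\chi\mu_\infty)\quad\text{uniformly in }B_R,$$
with continuous limit. Suppose that, locally uniformly, $w_i\le o(1)$ on $\supp\mu_i$ and $w_i\ge-o(1)$ on $S_i$. If $\mu_\infty\ne0$, then we are in the case of positive capacity, $w\ge0$ on $L$, and $w=0$ on $\supp\mu_\infty$.
\end{lemma}
\begin{proof}
Every point of $\supp\mu_\infty$ is a limit of points of $\supp\mu_i$. By lower semicontinuity of potentials, $w\le0$ on $\supp\mu_\infty$. So $\mu_\infty$ has locally finite energy, which forces $2\gamma<k$.

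Let $f\in C_c(L)$ be nonnegative. Since $|x'|^{-2\gamma}$ is locally integrable on $L$, the functions $z\mapsto\int K((x',\phi_i(x'))-z)f(x')\,dx'$ converge locally uniformly. It follows that $\int_Lwf\ge0$. At every point of $L$, a potential of $\chi\mu_\infty$ is the limit of its averages over balls of $L$. Hence $w\ge0$ everywhere on $L$.
\end{proof}

In our applications $w=q+V$. Here $q$ is a polynomial, and $V$ is obtained by integrating the kernels $K(\cdot-z)$ or $K_z^N$ against $\mu_\infty$. So $V$ is even in $x_n$ and $L_{a'}V=-c\mu_\infty$. Let $\tilde q$ be the even $L_{a'}$-harmonic polynomial that equals $q$ on $L$ (see \cite[Lemma 5.2]{gr}). Then
\begin{equation}\label{W}
W:=\tilde q+V\quad\text{is a nonzero thin solution.}
\end{equation}
Indeed, $W=w$ on $L$, the energy is locally finite, and $W$ is continuous by the continuity principle for Riesz potentials \cite{lan}.

\subsection{Approximation at a given scale}
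Let $0\in\Sigma^k_d$ and fix an integer $N>d+2\gamma$. Define
$$\MM(r):=\max\Big\{r^N,\ \sup_{\rho\ge r}(r/\rho)^N\mu(B_\rho)\Big\},\qquad\eps_r:=r^{-d-2\gamma}\MM(r).$$
By Lemma \ref{unif}, $\eps_r\to0$ as $r\to0$. Also $\mu_r(B_R)\le\eps_rR^N$ for $R\ge1$.

Let $P_r$ be the sum of $\int_{|y|\ge1}T^N_y\,d\mu_r(y)$ and the Taylor polynomial of degree $N$ of $v_r^{\rm an}$. Then $v_r=P_r+V_r$, where
$$V_r=K*(\mu_r|_{B_1})+\int_{|y|\ge1}K^N_y\,d\mu_r(y)+O(r^{N+1-d}|x|^{N+1}).$$
The last term is analytic, and $r^{N+1-d}\le r\eps_r$. By \eqref{tay},
\begin{equation}\label{V}
\fint_{B_R}|V_r|\le C\eps_rR^N\qquad\text{for }1\le R\le c/r .
\end{equation}
In particular $P_r\to p$.

Put $R_r:=\eps_r^{-1/(N+1)}$. Then $rR_r\to0$, so \eqref{V} also gives $R_r^{-d}P_r(R_r\,\cdot)\to p$. Therefore the functions $\phi_r$ and $\omega_{\alpha,r}$ associated with $P_r$ in \eqref{omega} are holomorphic for $|x'|\le R_r$, and there $|\omega_{\alpha,r}|\le CR_r^d$. Moreover $\phi_r\to0$ locally uniformly. By Cauchy's estimates, on every compact set $\omega_{\alpha,r}$ differs by $o(\eps_r)$ from a polynomial of degree at most $N':=N+d+1$.

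We define
$$\delta_r:=\eps_r+\max_\alpha\|\omega_{\alpha,r}\|_{L^\infty(B_1\cap L)},\qquad
Q_r:=P_r-\sum_{|\alpha|<d}\frac{\omega_{\alpha,r}(x')}{\alpha!}(x''-\phi_r(x'))^\alpha .$$
Along subsequences, $\omega_{\alpha,r}/\delta_r$ converges locally smoothly to a polynomial $q_\alpha$ of degree at most $N'$. On every compact set, Taylor's formula gives for small $r$
\begin{equation}\label{Q}
c|x''-\phi_r(x')|^d\le Q_r(x)\le C|x''-\phi_r(x')|^d .
\end{equation}

\subsection{Nearby singular points}
\begin{lemma}\label{near}
Consider a sequence $r\to0$ and points $y=y_r\in B_1$ with $ry\in\Gamma_d$. Put $\xi:=y''-\phi_r(y')$ and $\tilde Q:=Q_r(\cdot-\xi)$. There are $c,C>0$ such that, eventually along the sequence,
\begin{gather}
|\xi|+\max_\alpha|\omega_{\alpha,r}(y')|\le C\eps_r^c\delta_r^{1-c},\label{n1}\\
\fint_{B_\rho(y)}|v_r-\tilde Q|\le C\delta_r\rho^\beta\qquad\text{for }\rho\le1.\label{n2}
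\end{gather}
\end{lemma}
\begin{proof}
Let $\tilde\delta:=\delta_r+|\xi|$, which tends to $0$. We move the origin to $y$ and put $\nu:=\mu_r|_{B_2}$. In $B_1$ we have
$$v_r=\tilde Q+G+K*\nu,\qquad G:=P_r-\tilde Q+(V_r-K*\nu).$$
Here $\|V_r-K*\nu\|_{C^d(B_1)}\le C\eps_r$ and $\|G\|_{C^d(B_1)}\le C\tilde\delta$.

By Lemma \ref{unif}, $\Theta:=\sup_{\rho>0}\rho^{-\beta-2\gamma}\nu(B_\rho)$ is finite. Write $K*\nu=T+V$, with $T:=\int T_z^{d-1}d\nu(z)$ and $V:=\int K_z^{d-1}d\nu(z)$. Since $d-1<\beta<d$, \eqref{tay} gives
\begin{equation}\label{Vb}
\fint_{B_\rho}|V|\le C\Theta\rho^\beta\qquad\text{for all }\rho>0.
\end{equation}
Both $v_r$ and $\tilde Q$ are $O(|x|^d)$. So $-T$ is the Taylor polynomial of degree $d-1$ of $G$, and
\begin{equation}\label{dec}
v_r=\tilde Q+V+O(\tilde\delta|x|^d)\qquad\text{in }B_1 .
\end{equation}

\textbf{Step 1.} We claim that $\Theta\le C\tilde\delta$. Otherwise $\Theta/\tilde\delta\to\infty$ along a subsequence. Choose $\rho$ with $\nu(B_\rho)\ge\frac12\Theta\rho^{\beta+2\gamma}$. Since $\nu(B_2)\le C\tilde\delta$, we have $\rho\to0$.

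The measures $\nu(\rho\,\cdot)/(\Theta\rho^{\beta+2\gamma})$ subconverge to some $\nu_\infty\ne0$. It satisfies $\nu_\infty(B_R)\le R^{\beta+2\gamma}$ for all $R>0$. It is supported in $L$, because Lemma \ref{unif} gives $p(z)\le o(1)|z|^d$ on $\supp\nu$.

By \eqref{dec} and \eqref{Q}, we have $V\le C\tilde\delta|x|^d$ on $\supp\nu\cap B_1$, and $V\ge-C\tilde\delta|x|^d$ on $\{\tilde Q=0\}\cap B_1$. The set $\{\tilde Q=0\}$ is a graph through the origin whose slope tends to $0$. So Lemma \ref{lin} applies to the functions $V(\rho\,\cdot)/(\Theta\rho^\beta)$.

We conclude that the capacity is positive and that $W=\int K_z^{d-1}d\nu_\infty$ is a nonzero thin solution. It satisfies $\fint_{B_R}|W|\le CR^\beta$ for all $R>0$. By (F1) and (F2), $W$ is $\beta$-homogeneous. This contradicts the choice of $\beta$.

\textbf{Step 2.} We now know that $\nu(B_\rho)\le C\min\{\eps_r,\tilde\delta\rho^{\beta+2\gamma}\}$. Choose $c>0$ with $(1-c)(\beta+2\gamma)>d-1+2\gamma$. Summing over dyadic $\rho$, we see that the coefficients of $T$ are bounded by $C\eps_r^c\tilde\delta^{1-c}$. Since $\tilde Q$ vanishes to order $d$ at $y$, this gives
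$$|\partial^\alpha P_r(y)|\le C\eps_r^c\tilde\delta^{1-c}\qquad\text{for }|\alpha|<d .$$
As $\DD P_r$ is close to $x''$ in $C^1$, we have $|\xi|\le2|\DD P_r(y)|\le C\eps_r^c\tilde\delta^{1-c}$. Hence $\tilde\delta\le C\delta_r$, and \eqref{n1} follows. Estimate \eqref{n2} follows from \eqref{Vb}, \eqref{dec} and Step 1.
\end{proof}

\begin{lemma}\label{doub}
Consider a sequence $r\to0$ along which either $\eps_r/\delta_r\to0$ or $\inf\mu(B_r)/\MM(r)>0$. Fix $\kappa,\eta\in(0,1)$. Then, eventually along the sequence, $\Gamma_d\cap B_r$ is covered by $C_*\eta^{-(k-1+\kappa)}$ balls of radius $\eta r$. Here $C_*$ is the constant of Lemma \ref{cover} for $\mathcal Z_{N'}$.
\end{lemma}
\begin{proof}
By Lemma \ref{cover}, it suffices to find, inside any subsequence, a further subsequence and a set $Z\in\mathcal Z_{N'}$ that contains all limits $y_\infty$ of points $y_r\in B_1\cap r^{-1}\Gamma_d$. These limits lie in $L$, because $v_r\to p$. We may assume that $\omega_{\alpha,r}/\delta_r\to q_\alpha$ and that $\eps_r/\delta_r$ converges.

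If $\eps_r/\delta_r\to0$, some $q_\alpha$ is not zero. By \eqref{n1} we can take $Z=\{q_\alpha=0\}$.

Otherwise $\mu_r(B_1)\ge c\delta_r$, so $\mu_r/\delta_r$ subconverges to a nonzero measure supported in $L$. By \eqref{Q}, the function $w_r:=(v_r-Q_r)/\delta_r$ is nonpositive on $\supp\mu_r$ and nonnegative on the graph of $\phi_r$. Up to a subsequence, $w_r$ converges in $L^1_{\rm loc}$, and in the sense of Lemma \ref{lin}, to
$$w=\sum_\alpha q_\alpha(x')\frac{(x'')^\alpha}{\alpha!}+V,\qquad V:=\lim V_r/\delta_r .$$
Lemma \ref{lin} and \eqref{W} give a nonzero thin solution $W$ such that $W-w$ is a polynomial vanishing on $L$. By \eqref{V} and (F2), its frequency is at most $N'$.

By \eqref{n1}, $\xi/\delta_r$ subconverges to some $\xi_\infty$, and then $(Q_r-\tilde Q)/\delta_r\to\xi_\infty\cdot\nabla p$. This is also a polynomial vanishing on $L$. So \eqref{n2} gives a polynomial $q$, vanishing on $L$, such that $\fint_{B_\rho(y_\infty)}|W-q|\le C\rho^\beta$. Since $W$ is even in $x_n$, we may replace $q$ by its even part, which is $O(x_n^2)$. By (F2), $y_\infty\in\mathcal N(W)$, and we take $Z=\mathcal N(W)$.
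\end{proof}

\subsection{Proof of Proposition \ref{fin}}
Fix $\kappa\in(0,\frac14]$. Given a small $\eta$ with $1/\eta\in\mathbb N$, put $r_i:=2\sqrt n\,\eta^i$. We call the level $i$ \emph{thin} at $x_0$ if $\Gamma_d\cap B_{r_i}(x_0)$ is covered by $\eta^{-(k-1+2\kappa)}$ balls of radius $\eta r_i$.

\textbf{Step 1.} Let $x_0=0$ have finite order. We claim that for every sufficiently small $\eta$ there are infinitely many $l$ such that at most $\kappa l$ of the levels $i<l$ are not thin. In each case below we choose $N$ first, and then take $\eta$ so small that $C_*\le\eta^{-\kappa}$.

Suppose that $\mu$ is flat and that some formal series $\omega_\alpha$ has a nonzero term of degree $l_0$. Take $N>l_0+2d+2\gamma$. Then this term is not affected if $P$ is truncated at degree $N$. The coefficients of $P_r$ differ from those of $r^{-d}P_{\le N}(r\,\cdot)$ by $O(r^\infty)$. So $\delta_r\ge cr^{l_0}$, while $\eps_r\le Cr^{N-d-2\gamma}$. Thus $\eps_r/\delta_r\to0$, and by Lemma \ref{doub} all large levels are thin.

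Suppose instead that $\mu$ is not flat. Then there is $N_0$ such that $\mu(B_r)\ge r^{N_0}$ for arbitrarily small $r$. Take $N>\max\{2N_0/\kappa,d+2\gamma\}$. By Lemma \ref{doub}, every large level with $\mu(B_{r_i})\ge\eta^N\MM(r_i)$ is thin. The definition of $\MM$ gives
$$\MM(r_{i+1})\le\max\{\eta^N\MM(r_i),\,\mu(B_{r_i})\}\le\MM(r_i).$$
So $\MM(r_l)\le C\eta^{Nb_l}$, where $b_l$ is the number of non-thin levels below $l$. For infinitely many $l$ we also have $\MM(r_l)\ge r_{l+1}^{N_0}$. For these $l$ we get $b_l\le\kappa l/2+C$, which proves the claim.

\textbf{Step 2.} At a thin level, $\HH^k_\infty(\Gamma_d\cap B_{r_i})\le C\eta^{1/2}r_i^k$. Since $\eta$ can be arbitrarily small, this proves the density statement.

For the dimension bound, fix $\eta$ and consider the half-open cubes of the grids of side $\eta^i$. Call a cube \emph{thin} if $\Gamma_d$ meets at most $\eta^{-(k-1+3\kappa)}$ of its children. For small $\eta$, if the level $i$ is thin at $x_0$, then the cube of side $\eta^i$ containing $x_0$ is thin.

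Give mass $1$ to a unit cube. Split the mass of each cube equally among those children that meet $\Gamma_d$. A cube of side $\eta^l$ that meets $\Gamma_d$ and has at most $\kappa l$ non-thin ancestors receives mass at least $\eta^{lD}$, where $D:=k-1+(n+3)\kappa$. So the unit cube contains at most $\eta^{-lD}$ such cubes. The points that lie in such cubes for infinitely many $l$ therefore form a set of dimension at most $D$.

By Step 1, the union of these sets over the countably many values of $\eta$ contains all points of finite order. We conclude by letting $\kappa\to0$.\qed

\section{The Riesz kernel along complex geodesics}\label{kernel}

\subsection{Admissible families}
Let $\psi(t):=t+t^3$. For $0<\tau\le\frac14$ put $\Omega_\tau:=\psi(\{|t|\le\tau\})$. On this disc $\re\psi'>0$ and $\re(1+t\psi''/\psi')>0$, so $\psi$ is injective and $\Omega_\tau$ is convex. The set $\Omega_\tau$ is symmetric about both axes, and it is slightly flattened along the imaginary direction:
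\begin{equation}\label{oval}
\psi(|t|)^2-|\psi(t)|^2=4|t|^2(\im t)^2\ge|t|^2(\im\psi(t))^2 .
\end{equation}

Put $n_0:=n+10$, and let $\epsilon_0>0$ be a small dimensional constant. Consider a smooth map $X:\Omega_\tau\times\Sp\to\C^n$, holomorphic in $z\in\Omega_\tau$ and real for real $z$. A dot denotes the derivative in $z$. We call $X$ an \emph{admissible family of radius} $\tau$ if $X(-z,-\theta)=X(z,\theta)$ and
\begin{gather}
X(0,\theta)=0,\quad\dot X(0,\theta)=\theta,\quad\ddot X(0,\theta)\perp L,\quad\|X-z\theta\|_{C^{n_0}}\le\epsilon_0,\label{A1}\\
\dot X\cdot\dot X=1,\qquad\dot X\cdot\nabla_\theta X=0.\label{A2}
\end{gather}
We write $X_\theta(t):=X(\psi(t),\theta)$. For $k=1$, integrals over $\Sp$ are sums over two points and $\nabla_\theta=0$.

Admissible families arise from geodesics. Let $h$ be holomorphic on an open set containing $0$ and real at real points. Assume that $h-p=O(|x|^{d+1})$ and that $\|h-p\|_{C^{n_0+d+2}}$ is sufficiently small. With $F:=\DD h$, the geodesic equation on $\{F=0\}$ is
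\begin{equation}\label{geo}
\ddot X=-DF^T(DF\,DF^T)^{-1}D^2F[\dot X,\dot X],\qquad X(0)=0,\quad\dot X(0)=\theta .
\end{equation}
If its solutions exist on $\Omega_\tau$ for all $\theta\in\Sp$, they form an admissible family and $\DD h(X)=0$.

To see this, note that $F(X)$ has zero second derivative and zero initial data. So $\dot X$ and $\nabla_\theta X$ lie in $\ker DF$, while $\ddot X$ lies in the range of $DF^T$. This gives \eqref{A2}. The conditions in \eqref{A1} follow from $DF(0)=(0,I)$ and from the smallness in $C^{n_0}$ of the coefficients of \eqref{geo}.

\subsection{Domain of holomorphy}
Let $X$ be admissible of radius $\tau$. Fix $t_0\in(0,\tau]$ and $\theta_0\in\Sp$, and put $r:=\psi(t_0)$. For $w\in r^{-1}\Omega_{t_0}$, so that $|w|\le1$, define
$$\sigma(w,\theta):=r^{-2}\big(X(rw,\theta)-X(r,\theta_0)\big)^2=1-2w\,\theta\cdot\theta_0+w^2+\mathcal E(w,\theta),$$
$$\Delta:=|w-1|^2+1-\theta\cdot\theta_0 .$$

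By \eqref{A1}, we can write $r^{-1}X(rw,\theta)=w\theta+\frac r2w^2\ddot X(0,\theta)+Y$ with $\|Y\|_{C^{n_0-3}}\le C\epsilon_0r^2$. Since $\ddot X(0,\theta)\perp L$, it follows that $\|\mathcal E\|_{C^{n_0-3}}\le C\epsilon_0r^2$. At $(1,\theta_0)$ both $\mathcal E$ and its gradient vanish. By \eqref{A2}, so do $\partial_w^2\mathcal E$ and $\partial_w\nabla_\theta\mathcal E$. Moreover $\mathcal E$ is real for real $w$. Hence, with $\eta:=C\epsilon_0r^2$,
\begin{equation}\label{E}
|\mathcal E|+|\partial_w\mathcal E|+\Delta^{1/2}|\nabla_\theta\mathcal E|\le\eta\Delta,\qquad|\im\mathcal E|\le\eta\Delta\,|\im w| .
\end{equation}
In particular,
\begin{equation}\label{real}
\sigma\ge c\Delta\qquad\text{for }w\in[0,1].
\end{equation}

\begin{lemma}\label{cone}
If $|t|<t_0$ and $w=\psi(t)/r$, then $\dist(\sigma(w,\theta),\R_-)\ge c(1-|t|/t_0)^2$.
\end{lemma}
\begin{proof}
We first show that $\sigma\notin\R_-$. Suppose otherwise, and write $w=a+ib$ and $\varsigma=\theta\cdot\theta_0$. By symmetry we may assume $a\ge0$. By \eqref{real}, $b\ne0$.

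From $0=\im\sigma=2b(a-\varsigma)+\im\mathcal E$ we get $|a-\varsigma|\le\eta\Delta$. From
$$0\ge\re\sigma=1-|w|^2+2a(a-\varsigma)+\re\mathcal E$$
we then get $1-|w|^2\le3\eta\Delta$. Since $1-a\le1-|w|^2+b^2$, we have
$$\Delta\le2(1-a)+b^2+\eta\Delta\le3b^2+7\eta\Delta .$$
Therefore $1-|w|^2\le12\eta b^2$. In particular $|w|\ge\frac12$, and so $|t|\ge r/4$. Now \eqref{oval} gives $1-|w|^2\ge r^2b^2/16$. This is a contradiction if $\epsilon_0$ is small.

Thus $\re\sqrt\sigma$ is a positive harmonic function of $t$ in the disc $|t|<t_0$, and it is at least $\frac12$ at $t=0$. Harnack's inequality gives $\re\sqrt\sigma\ge c(1-|t|/t_0)$. Finally, $\dist(\sigma,\R_-)\ge(\re\sqrt\sigma)^2$.
\end{proof}

\subsection{Positivity of the Taylor coefficients}
We write $[t^j]f$ for the coefficient of $t^j$ in $f$. Put $\lambda:=2\gamma-k+1=n-k+1-2s\ge0$.

\begin{proposition}\label{pos}
There are $c,J_0>0$, depending only on $n$ and $s$, such that for all even $J\ge J_0$
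$$[t^J]\int_{\Sp}K\big(X_\theta(t)-X_{\theta_0}(t_0)\big)\,d\theta\ \ge\ c\,J^{\lambda-1}\,t_0^{-2\gamma-J}.$$
\end{proposition}
\begin{proof}
For complex $|\upsilon|<1$ put $w(\upsilon):=\psi(t_0\upsilon)/r$ and $f(\upsilon):=\int\sigma(w(\upsilon),\theta)^{-\gamma}d\theta$. The function $f$ is even, and it is holomorphic by Lemma \ref{cone}. We have to show that $[\upsilon^J]f\ge cJ^{\lambda-1}$.

\textbf{Step 1.} We claim that
\begin{equation}\label{f2}
|f''(\upsilon)|\le C|1-\upsilon|^{-\lambda-2}\qquad\text{for }\re\upsilon\ge0 .
\end{equation}
For such $\upsilon$ we have $\re w\ge0$, and $\rho:=|w-1|$ is comparable to $|\upsilon-1|$. We first check that
\begin{equation}\label{nd}
|\sigma|+\Delta^{1/2}|\nabla_\theta\sigma|\ge c\Delta .
\end{equation}
By \eqref{E} it suffices to do this for $\sigma_0:=\sigma-\mathcal E=(w-1)^2+w|\theta-\theta_0|^2$. There are four cases.
\begin{itemize}
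\item If $|w|\le\frac14$, then $|\sigma_0|\ge c$.
\item If $|\theta-\theta_0|\le\rho/2$, then $|\sigma_0|\ge\frac34\rho^2$.
\item If $|\theta+\theta_0|\le\frac12$, then $|\sigma_0|\ge|w+1|^2-\frac14\ge\frac34$.
\item Otherwise $|\nabla_\theta\sigma_0|\ge c|\theta-\theta_0|\ge c\Delta^{1/2}$.
\end{itemize}

Take a dyadic partition of unity on $\Sp$. For each scale $\varrho=2^l\rho\le C$, $l\ge0$, it consists of a bounded number of pieces of diameter comparable to $\varrho$, on which $\Delta$ is comparable to $\varrho^2$. We have
$$\partial_\upsilon^2\sigma^{-\gamma}=-\gamma\,\sigma_{\upsilon\upsilon}\,\sigma^{-\gamma-1}+\gamma(\gamma+1)\,\sigma_\upsilon^2\,\sigma^{-\gamma-2}.$$
Rescale one piece to unit size. Then $\sigma/\varrho^2$, $\sigma_\upsilon/\varrho$ and $\sigma_{\upsilon\upsilon}$ are bounded in $C^{n+4}$. By \eqref{nd} and Lemma \ref{cone}, the function $\sigma/\varrho^2$ satisfies the hypotheses of Lemma \ref{ibp}. So the piece contributes at most $C\varrho^{k-1-2\gamma-2}=C\varrho^{-\lambda-2}$ to $f''$. Summing over the pieces gives \eqref{f2}.

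\textbf{Step 2.} Consider any sequence of data $(X,t_0,\theta_0)$ and of even integers $J\to\infty$. It suffices to find a subsequence along which $J^{1-\lambda}[\upsilon^J]f$ has a positive limit.

Put $H_J(\zeta):=J^{-\lambda-2}f''(1-\zeta/J)$. By \eqref{f2}, these functions are locally bounded in $\{\re\zeta>0\}$. Let $\zeta>0$ be real, and substitute $\theta=\exp_{\theta_0}(\vartheta/J)$ with $\vartheta\in\R^{k-1}$. By \eqref{A2} and Taylor's formula, along a subsequence
$$J^2\sigma\to A_0\zeta^2+\mathfrak g(\vartheta),$$
together with two derivatives in $\zeta$. Here $A_0=\lim w'(1)^2\ge1$, and $\mathfrak g$ is a positive definite quadratic form. By \eqref{real}, the rescaled integrand is bounded by $C(\zeta^2+|\vartheta|^2)^{-\gamma-1}$, which is integrable on $\R^{k-1}$. Hence
$$H_J(\zeta)\to\partial_\zeta\Big(-2\gamma A_0\zeta\int_{\R^{k-1}}\big(A_0\zeta^2+\mathfrak g(\vartheta)\big)^{-\gamma-1}d\vartheta\Big)=B\zeta^{-\lambda-2},\qquad B>0 .$$
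By Vitali's theorem, the convergence is locally uniform in $\{\re\zeta>0\}$.

Since $f$ and $J$ are even, Cauchy's formula gives
$$J(J-1)\,[\upsilon^J]f=\frac1\pi\int_{-\pi/2}^{\pi/2}f''(\upsilon)\,\upsilon^{2-J}d\alpha,\qquad\upsilon=(1-1/J)e^{i\alpha}.$$
We substitute $\alpha=-x/J$ and use \eqref{f2} for dominated convergence. This yields
$$J^{1-\lambda}[\upsilon^J]f\to\frac B\pi\int_\R\frac{e^{1+ix}}{(1+ix)^{\lambda+2}}\,dx=\frac{2B}{\Gamma(\lambda+2)}>0,$$
where $\Gamma(\cdot)$ is Euler's function.
\end{proof}

Both results are stable under perturbations that are polynomially small in the degree.

\begin{corollary}\label{pert}
Let $j$ be even and large, and put $\ell:=j^{-n-4}$. Let $y\in\R^n$ satisfy $|y-X_{\theta_0}(t_0)|\le\ell t_0$.
\begin{enumerate}
\item For $|t|\le(1-1/j)t_0$ and $\zeta\in\C^n$ with $|\zeta|\le10\ell t_0$, we have $(X_\theta(t)+\zeta-y)^2\notin\R_-$ and $|K(X_\theta(t)+\zeta-y)|\le Cj^nt_0^{-2\gamma}$.
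\item $[t^{j+d}]\int_{\Sp}K(X_\theta(t)-y)\,d\theta\ge cj^{-1}t_0^{-2\gamma-j-d}$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma \ref{cone}, the unperturbed square is at distance at least $ct_0^2j^{-2}$ from $\R_-$. The perturbation changes it by at most $C\ell t_0^2$. This gives (1), because $2\gamma<n$. It also shows that $K$ changes by at most $C\ell j^{n+2}t_0^{-2\gamma}=Cj^{-2}t_0^{-2\gamma}$. Now (2) follows from Proposition \ref{pos} and Cauchy's estimate on the circle $|t|=(1-1/j)t_0$.
\end{proof}

\section{Unique continuation}\label{uc}
Let $0\in\Sigma^k_d$ have infinite order, and let $P$ be the Taylor series of $v$. We write $K_y:=K_y^d$ and $b:=2\gamma+d+1$. In this section the constants may depend on $p$ and $\DD$, but not on $j$.

\subsection{The inductive statement}
For an even integer $j$ put
$$\delta:=j^{-1/2},\qquad\ell:=j^{-n-4},\qquad\eps:=j^{-A}.$$
We fix $A=A(n,d)$ so large that
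\begin{equation}\label{AA}
\eps^{1/10}\le j^{-1}\ell^{\,n_0+d+2}\qquad\text{and}\qquad\eps^{1/(2d)}\le j^{-1}\ell .
\end{equation}
We then fix an even $j_0$, large enough for all the arguments below. For an admissible family $X$ we define the tube
$$\TT(X,\tau,\ell):=\{X_\theta(t)+\zeta:\ |t|\le\tau,\ \theta\in\Sp,\ \zeta\in\C^n,\ |\zeta|<\ell\}.$$

We say that $(H_j)$ holds if there are a radius $\tau\in[\frac15+12\delta,\frac14]$, an admissible family $X$ of radius $\tau$, functions $h$ and $g$ that are real at real points, and a Borel set $E\subset\supp\mu\setminus\{0\}$, with the following properties.
\begin{enumerate}
\item[(a)] $h$ is holomorphic in $\TT(X,\tau,\ell)$, with $\|h-p\|_{C^{n_0+d+2}}\le j_0^{-1}-j^{-1}$ and $h-p=O(|x|^{d+1})$. The family $X$ solves \eqref{geo} for $h$.
\item[(b)] $g$ is holomorphic in $\TT(X,\tau-\delta,\ell)$, with $|g|\le\eps^{9/10}$ and $g=O(|x|^{d+1})$.
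\item[(c)] With $\nu:=\mu|_E$, we have $v=h+g+\int K_y\,d\nu(y)$ at the real points of $\TT(X,\tau-\delta,\ell)$.
\item[(d)] $\int|y|^{-b}d\nu\le\eps$, and $E$ contains $\supp\mu\cap B_{1/10}\setminus\{0\}$.
\item[(e)] Every $y\in E$ has the form $y=X_{\theta_y}(t_y)+t_y\zeta_y$, with $0<t_y\le\tau$, $\zeta_y\in\R^{n-k}$ and $|\zeta_y|\le\ell/2$.
\end{enumerate}
For real $z$, the map $z\theta\mapsto X(z,\theta)$ is $C\epsilon_0$-close to the identity in the Lipschitz norm. So $t_y$ and $\theta_y$ are continuous functions of $y'$, and $t_y$ is comparable to $|y|$.

\begin{lemma}\label{base}
If $r$ is small enough, then $(H_{j_0})$ holds for $v_r$ and $\mu_r$.
\end{lemma}
\begin{proof}
Take $\tau=\frac14$, $h=p$, $X=z\theta$ and $E=\supp\mu_r\cap\{0<|y|\le\psi(\frac14)\}$. Property (e) holds for small $r$, because $|y''|=o(|y|)$ on $\supp\mu$. Property (d) holds because $\int|y|^{-b}d\mu_r=r\int|y|^{-b}d\mu\to0$.

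Let $g$ be the sum of $\int_{\R^n\setminus E}K_y\,d\mu_r$ and the Taylor remainder of order $d+1$ of $v_r^{\rm an}$. Then (c) holds, since $P_{\le d}=p$.

For $|z|<|y|$ we have $(z\theta-y)^2=|y|^2(1-e^{i\alpha}z/|y|)(1-e^{-i\alpha}z/|y|)$ for some real $\alpha$, and this number is not in $\R_-$. As in Lemma \ref{cone}, its distance from $\R_-$ is at least $c(|y|-|z|)^2$. Together with \eqref{tay}, this shows that for $|y|>\psi(\frac14)$ the function $K_y$ is holomorphic in $\TT(X,\tau-\delta,\ell)$ and bounded there by $C(j_0)|y|^{-b}$. So $g=O(r)$ in this tube, which gives (b).
\end{proof}

\subsection{The inductive step}
\begin{proposition}\label{step}
If $j\ge j_0$, then $(H_j)$ implies $(H_{2j})$.
\end{proposition}
\begin{proof}
We mark the objects of the new stage with a plus sign. Since $\mu$ is flat, the quantity
$$M(\varrho):=\varrho^j\int t_y^{-2\gamma-d-j}d\nu(y)$$
is finite.

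\textbf{Step 1. Truncation.} Fix $\theta\in\Sp$, and let $0<\varrho\le\tau-2\delta$ satisfy $M(\varrho)\le\eps^{3/2}$. For $\zeta\in\C^{n-k}$ consider the formal series in $t$
$$G(t,\zeta):=t^{-d}P(X_\theta(t)+t\zeta).$$
By (c), it splits as $G=G_h+G_g+G_\nu$.

The first two terms are holomorphic for $|t|\le\tau-\delta$ and $|\zeta|<\ell$. By the maximum principle in $t$, we have $|G_g|\le C\eps^{9/10}$, and the $\zeta$-derivatives of $G_h$ of order at most $d$ are bounded. By (a),
$$\DD_\zeta G_h(t,0)=0,\qquad D_\zeta^dG_h=D^dp+O(j_0^{-1}).$$

Let $G_\nu^j$ be the truncation of $G_\nu$ at degree $j$ in $t$. By Corollary \ref{pert}(1), \eqref{tay} and Cauchy's estimate, for $1\le l\le j$ and $|\zeta|<\ell$,
$$\big|[t^{l+d}]K_y(X_\theta(t)+t\zeta)\big|\le Cj^nt_y^{-2\gamma-d-l}.$$
The coefficients of lower degree vanish. Since $(\varrho/t_y)^l\le\varrho/t_y+(\varrho/t_y)^j$, we get
\begin{equation}\label{Gnu}
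|G_\nu^j|\le Cj^{n+1}(\eps+M(\varrho))\le\eps^{9/10}\qquad\text{for }|t|\le\varrho,\ |\zeta|<\ell .
\end{equation}

Put $\tilde G:=G_h+G_g+G^j_\nu$. By \eqref{AA}, on $\{|t|\le\varrho,\ |\zeta|\le\ell/2\}$ the $\zeta$-derivatives of $\tilde G-G_h$ of order at most $d$ are bounded by $\eps^{4/5}$. By the contraction principle, the equation $\DD_\zeta\tilde G=0$ has a unique solution $\zeta^*(t)$ in this set. It is holomorphic, it is real for real $t$, and
$$|\zeta^*|\le2\eps^{4/5}.$$
Also $\zeta^*(0)=0$, because $\tilde G(0,\zeta)=p(\zeta)$.

We now use that the origin has infinite order. Let $\phi$ be the formal graph of Section \ref{formal}. The formal equation $\DD_\zeta G=0$ has a unique solution $\hat\zeta(t)$ without constant term. It is determined by the requirement that $X_\theta(t)+t\hat\zeta(t)$ lie on the graph of $\phi$. Since all $\omega_\alpha$ vanish, we have $\partial_\zeta^\alpha G(t,\hat\zeta(t))=0$ for $|\alpha|<d$.

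The series $\tilde G$ and $G$ agree modulo $t^{j+1}$, and hence so do $\zeta^*$ and $\hat\zeta$. Therefore
\begin{equation}\label{van}
\partial_\zeta^\alpha\tilde G(t,\zeta^*(t))=O(t^{j+1})\quad\text{as }t\to0,\qquad|\alpha|<d .
\end{equation}

\textbf{Step 2. Improvement of the mass.} We expand $\tilde G(t,\cdot)$ at $\zeta^*(t)$:
$$\tilde G(t,0)=\tilde G(t,\zeta^*)-\nabla_\zeta\tilde G(t,\zeta^*)\cdot\zeta^*+\mathcal R(t),\qquad|\mathcal R|\le C\eps^{8/5}.$$
By \eqref{van}, only $\mathcal R$ contributes to the coefficient of $t^j$. We apply Cauchy's estimate to $\mathcal R$ on $|t|=\varrho$, and to $G_h+G_g$ on $|t|=\tau-\delta$. Since $(\varrho/(\tau-\delta))^j\le e^{-\sqrt j}$, this gives
$$\varrho^j\,\big|[t^j]G_\nu(t,0)\big|\le C\eps^{8/5}+Ce^{-\sqrt j}.$$

We integrate this bound in $\theta$, and we estimate the integral from below with Corollary \ref{pert}(2). The subtracted term $T_y^d(X_\theta(t))$ is holomorphic for $|t|\le\tau$ and bounded by $Ct_y^{-2\gamma-d}$. So its total contribution is at most $C\eps(\varrho/\tau)^j\le Ce^{-\sqrt j}$. We obtain
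$$cj^{-1}M(\varrho)\le C\eps^{8/5}+Ce^{-\sqrt j}.$$
By \eqref{AA}, this is impossible if $M(\varrho)=\eps^{3/2}$. But $M$ is continuous and $M(0)=0$. Therefore
$$M(\tau-2\delta)<\eps^{3/2},$$
and Step 1 applies with $\varrho=\tau-2\delta$.

Define $E^+:=\{y\in E:t_y\le\tau-4\delta\}$. Then
$$\int_{E^+}|y|^{-b}d\nu\le CM(\tau-2\delta)\le\eps^+ .$$
Since $\tau-4\delta\ge\frac15$, property (d) holds at the new stage.

\textbf{Step 3. Location of the remaining mass.} Let $y\in E^+$, and use Step 1 with $\theta=\theta_y$ and $\varrho=\tau-2\delta$. By \eqref{van} and the Schwarz lemma,
$$|\partial_\zeta^\alpha\tilde G(t_y,\zeta^*(t_y))|\le Ce^{-\sqrt j}\qquad\text{for }|\alpha|<d .$$
Since $p$ is elliptic and $D_\zeta^d\tilde G$ is close to $D^dp$, Taylor's formula gives
$$\tilde G(t_y,\zeta_y)\ge c|\zeta_y-\zeta^*(t_y)|^d-Ce^{-\sqrt j}.$$
On the other hand $v(y)=0$. So (c), (d) and \eqref{low} give $(h+g)(y)\le C\eps|y|^{d+1}$. Together with \eqref{Gnu}, this yields $\tilde G(t_y,\zeta_y)\le C\eps^{9/10}$. We conclude that
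\begin{equation}\label{close}
|\zeta_y|\le\eps^{1/(2d)}\qquad\text{for all }y\in E^+.
\end{equation}

\textbf{Step 4. The new stage.} Put
$$h^+:=h+g,\qquad g^+:=\int_{E\setminus E^+}K_y\,d\nu(y),\qquad\tau^+:=\tau-\tfrac72\delta .$$
Since $\delta^+=\delta/\sqrt2$, we have $\tau^+\ge\frac15+12\delta^+$.

By \eqref{AA}, $\|g\|_{C^{n_0+d+2}}\le\eps^{4/5}\le1/(2j)$ in $\TT(X,\tau-\delta,\ell/2)$. Let $X^+$ solve \eqref{geo} for $h^+$. As long as $|X^+-X|<\ell/2$, Gronwall's inequality along the rays of $\Omega_{\tau-\delta}$ gives
\begin{equation}\label{XX}
|X^+(z,\theta)-X(z,\theta)|\le C\eps^{4/5}|z| .
\end{equation}
The right-hand side is much smaller than $\ell$. So $X^+$ exists on $\Omega_{\tau-\delta}$, it is admissible, and
$$\TT(X^+,\tau^+,\ell^+)\subset\TT(X,\tau-\delta,\ell/2).$$
This proves (a).

If $y\in E\setminus E^+$ and $|t|\le\tau^+-\delta^+$, then $t_y>\frac15$ and $|t|\le t_y-\delta/5$. By \eqref{XX} and Corollary \ref{pert}(1), applied to the old family $X$, the function $g^+$ is holomorphic in $\TT(X^+,\tau^+-\delta^+,\ell^+)$. It satisfies $|g^+|\le Cj^n\eps\le(\eps^+)^{9/10}$ there. This proves (b), and (c) holds by construction.

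Finally, let $y\in E^+$. By \eqref{XX} and the Lipschitz inverse function theorem, $y$ has a representation as in (e) with respect to $X^+$, with $t_y^+=t_y(1+O(\eps^{4/5}))\le\tau^+$. By \eqref{close} and \eqref{AA}, we have $|\zeta_y^+|\le C\eps^{1/(2d)}\le\ell^+/2$. This proves (e).
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
By Lemma \ref{base} and Proposition \ref{step}, there is $r>0$ such that $(H_j)$ holds for $v_r$ and $\mu_r$ for all $j=2^ij_0$. By (d), $\mu_r(B_{1/10}\setminus\{0\})\le j^{-A}$ for all these $j$. Also $\mu(\{0\})=0$, since $\mu$ is flat. Hence $\mu(B_{r/10})=0$.\qed

\section{Structure of the singular strata}\label{final}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\mathcal A$ be the set of points of infinite order of $\Sigma^k_d$, and let $\mathcal S$ be the set of points of finite order. Suppose that $0\in\mathcal A$. By Theorem \ref{thm2} and \eqref{rep}, $v$ is analytic near $0$ and equals the sum of its Taylor series $P$.

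By the analytic implicit function theorem, $S:=\{\DD v=0\}$ is, near $0$, an analytic graph $x''=\phi(x')$. The analytic functions $\omega_\alpha$ have zero Taylor series, so they vanish. Since $p$ is elliptic, Taylor's formula in $x''$ gives
$$c\dist(x,S)^d\le v(x)\le C\dist(x,S)^d\qquad\text{near }0 .$$
So the contact set coincides with $S$ near $0$. Every point of $S$ close to $0$ belongs to $\Sigma^k_d$, with the tangent space of $S$ as its spine, and it has infinite order.

This proves (1), and it shows that $\mathcal A$ is open in $\Lambda$. Parts (2) and (3) now follow from Proposition \ref{fin}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We apply Theorem \ref{thm1} to $\Gamma_2^k=\Sigma_2^k$. The two alternatives in (1) correspond to $\mathcal A=\emptyset$ and $\mathcal A\ne\emptyset$. There are no regular points near a point of $\mathcal A$, which gives (2). For (3), note that $\liminf_{r\to0}r^{-k}\HH^k_\infty(M\cap B_r(x_0))>0$ at every $x_0\in M$. By Theorem \ref{thm1}(3), it follows that $M\cap\Gamma_2^k\subset\mathcal A$.
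\end{proof}

\begin{remark}[Sharpness]\label{sharp}
In the following examples $u\equiv0$.
\begin{enumerate}
\item If $\vf=-|x''|^2-x_1^4$, the free boundary is the $(k-1)$-plane $\{x''=0,\ x_1=0\}$. It lies in $\Gamma_2^k$ and coincides with $\mathcal S$. So the bound $k-1$ is attained.
\item Let $\vf=-|x''|^2-f(x')$, where $f\ge0$ is smooth, small in $C^2$, and vanishes to infinite order on its zero set. Then $\Gamma^k_2$ can be any closed subset of $L$ (compare \cite{fz}). So analyticity cannot be replaced by smoothness.
\item If $s<1$, $n\ge3$ and $\vf=-x_1^2x_2^2$, then $\Gamma_4^{n-2}=\{x_1=x_2=0\}$. The contact set is not a manifold near any point of this stratum. So Theorem \ref{thm1} does not hold with $\Gamma^k_{2m}$ in place of $\Sigma^k_{2m}$.
\end{enumerate}
\end{remark}

\appendix
\section{An integration by parts lemma}
\begin{lemma}\label{ibp}
Let $0<\alpha<n+3$. Let $f$ be a smooth function on the unit ball of $\R^{k-1}$ with values in $\C\setminus\R_-$. Suppose that $\|f\|_{C^{n+4}}\le C_0$ and $|f|+|\nabla f|\ge1/C_0$. Then every smooth $\chi$ with compact support in the ball satisfies
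$$\Big|\int\chi f^{-\alpha}\Big|\le C(n,\alpha,C_0)\|\chi\|_{C^{n+3}} .$$
\end{lemma}
\begin{proof}
We split $\chi$ using a smooth function of $|f|^2$. The part where $|f|\ge1/(4C_0)$ is bounded trivially. So we may assume that $|\nabla f|\ge1/(2C_0)$ on $\supp\chi$.

Put $Y:=|\nabla f|^{-2}\,\overline{\nabla f}\cdot\nabla$. Then $Y\Phi(f)=\Phi'(f)$ for every holomorphic $\Phi$. Let $\Phi$ be a primitive of order $n+3$ of $z^{-\alpha}$ on $\C\setminus\R_-$. It is bounded on bounded sets, because $\alpha<n+3$. We have $f^{-\alpha}=Y^{n+3}\Phi(f)$, and the estimate follows by integrating by parts $n+3$ times.
\end{proof}

\end{document}
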